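\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title[Quantization of birational canonical transformations]
{Unitary quantization of birational canonical transformations
over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a local field of characteristic zero. We ask whether the
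Schr\"odinger representation on $L^2(F^n)$ extends projectively to the
group of birational transformations of $F^{2n}$ that preserve the
Liouville form up to an exact form. For $n=1$ we construct an extension
over every $F$. It is obtained from a birational analogue of the
Jung--van der Kulk theorem, which we prove over any field of
characteristic zero. For $n\geq2$ and $F\neq\C$ we show that no extension
exists. The obstruction is a Hilbert symbol of rational functions. On the
subgroup that fixes $n-1$ position coordinates, it is removed by working
modulo Weil indices.
\end{abstract}

\maketitle

\section{Introduction}

Weil showed in \cite{W} that the affine symplectic group over a local
field $F$ acts projectively on $L^2(F^n)$. The action is generated by
Fourier transforms, affine changes of variables, and multiplications by
$\psi(f)$, where $\psi$ is an additive character and $f$ is a quadratic
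polynomial. The last two kinds of operators remain unitary when the change
of variables is birational and $f$ is an arbitrary rational function. Each
of these operators has a classical counterpart, a birational
transformation of $F^{2n}$ that changes the Liouville form
$\theta=\sum p_i\,\dd x_i$ by the differential of a rational function. We
write $G_n(F)$ for the group of all such transformations.

Operators of this kind occur in Kazhdan's algebraic integration
\cite{Kaz}, in Kontsevich's proposal for integrable systems over local
fields \cite[\S2.4]{K1}, and in the multiplication kernels of birational
type of Kontsevich and Odesskii \cite{KO}. On the algebraic side,
Belov-Kanel and Kontsevich conjectured that polynomial symplectomorphisms
have a canonical quantization \cite{BK}; see also \cite{K2}. The
corresponding analytic question for birational maps is the following.

\medskip
\noindent\textbf{Problem.} \emph{Does $G_n(F)$ have a projective unitary
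representation on $L^2(F^n)$ that extends Weil's representation?}
\medskip

We recall an affirmative answer as a conjecture of Kontsevich, but we have
not located a printed statement, and so we give a precise formulation in
Section~\ref{subsec:notation}. For polynomial automorphisms of the plane an
extension comes from the theorem of Jung and van der Kulk \cite{J,vdK},
which describes their group as an amalgamated product. For the form
$\dd x\wedge\dd y/xy$, Blanc \cite{Bl} found generators of the birational
symplectic group and proved Usnich's presentation of a distinguished
subgroup. That presentation contains a relation of order five, whose
quantization is the pentagon identity for the quantum dilogarithm
\cite{G}. We are not aware of an earlier answer for $G_n(F)$ in any rank.

Our first result is that the answer is affirmative for $n=1$, over every
local field of characteristic zero (Corollary~\ref{cor:rank-one}). The
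reason is that $G_1$ has no analogue of the pentagon relation. Over any
field of characteristic zero it is the amalgamated product of the affine
group and the group of maps that preserve the fibration by $x$
(Theorem~\ref{thm:amalgam}). The main step is to lower the degree of a
given transformation. For this we adapt to a pencil of rational curves the
algorithm of Katz \cite{Kat} and Deligne--Arinkin \cite{A} for rigid
connections. A resultant takes the place of the index of rigidity, and
exactness makes middle convolution unnecessary.

Our second result is that the answer is negative for $n\geq2$ and
$F\neq\C$ (Theorem~\ref{thm:no-extension}). Even the Schr\"odinger
representation of the translations does not extend, whatever operators one
assigns to the other transformations. The proof uses the description of
the metaplectic cocycle by Hilbert symbols \cite{W,Ku}. When the other
coordinates enter as parameters, this cocycle becomes a non-constant
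function. For transformations that fix $n-1$ position coordinates we prove
that there is no obstruction beyond Weil indices
(Theorem~\ref{thm:fibred}). Thus the problem is settled for every $n$ when
$F\neq\C$. For $F=\C$ and $n\geq2$ we obtain a representation of this
subgroup only, and the question for all of $G_n(\C)$ remains open.

In Section~\ref{sec:plane} we introduce two subgroups of $G_1$ and show
that there are no unexpected relations between them. In
Section~\ref{sec:reduction} we prove that they generate.
Section~\ref{sec:operators} constructs the representations, and
Section~\ref{sec:obstruction} proves the negative result. The facts about
the Weil index that we need are listed in the appendix.

\subsection{Notation}\label{subsec:notation}
The letter $k$ denotes a field of characteristic zero. The group $G_n(k)$
consists of the birational self-maps $g$ of affine $2n$-space over $k$ for
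which $g^*\theta-\theta=\dd S$ with $S$ rational. It contains
\begin{itemize}
\item the maps $T_f(x,p)=(x,p+\dd f)$, for $f\in k(x_1,\ldots,x_n)$;
\item the cotangent lifts $P_\varphi$ of the birational maps $\varphi$ of
$x$-space;
\item the map $w$ that replaces $(x_n,p_n)$ by $(p_n,-x_n)$ and fixes the
other coordinates.
\end{itemize}

The letter $F$ denotes a local field of characteristic zero, with a
nontrivial unitary character $\psi$, self-dual Haar measure, and module
$|\cdot|$. On $L^2(F^n)$ we have the unitary operators
\begin{equation}\label{eqn:operators}
U(T_f)\xi=\psi(f)\,\xi,\qquad
U(P_\varphi)\xi=|\det D\varphi^{-1}|^{1/2}\,\xi\circ\varphi^{-1},\qquad
U(w)=\cF,
\end{equation}
where $\cF$ is the Fourier transform in $x_n$, with kernel $\psi(-xy)$. The
translations of $F^{2n}$ are products of maps $T_f$ with $f$ linear and
$P_\varphi$ with $\varphi$ a translation. On them \eqref{eqn:operators}
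defines the Schr\"odinger representation. A projective representation is a
homomorphism to the unitary group modulo scalars. No continuity is assumed.

\section{Exact transformations of the plane}\label{sec:plane}

In this section and the next we take $n=1$ and put $L=k(x,p)$.

\subsection{Exact pairs}
We call $(X,P)\in L^2$ an \emph{exact pair} if $L=k(X,P)$ and
$P\,\dd X-p\,\dd x\in\dd L$. The map $g\mapsto(g^*x,g^*p)$ identifies
$G_1(k)$ with the set of exact pairs, and $G_1(k)$ acts on exact pairs by
substitution. Let $A=\SL_2(k)\ltimes k^2$ be the affine subgroup, and let
$J$ be the group of the maps
\begin{equation}\label{eqn:J}
P_\varphi T_f(x,p)=\Bigl(\varphi(x),\frac{p+f'(x)}{\varphi'(x)}\Bigr),
\qquad \varphi\in\PGL_2(k),\quad f\in k(x).
\end{equation}
The intersection $B=A\cap J$ consists of the maps \eqref{eqn:J} with
$\varphi$ affine and $f$ a polynomial of degree at most two. We have
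$A=B\cup BwB$.

\begin{lemma}\label{lem:J}
An exact pair $(X,P)$ has the form \eqref{eqn:J} if and only if
$X\in k(x)$.
\end{lemma}

\begin{proof}
Suppose $X\in k(x)$. Since $k(X)$ is algebraically closed in $L=k(X)(P)$,
we have $k(X)=k(x)$. So $X=\varphi(x)$ with $\varphi\in\PGL_2(k)$. The
identity $P\,\dd X-p\,\dd x=\dd S$ then gives $\partial S/\partial p=0$ and
$P=(p+S'(x))/\varphi'(x)$. The converse is clear.
\end{proof}

\subsection{Growth of degrees}
The next result uses exactness through the fact that the derivative of a
rational function has no residues.

\begin{proposition}\label{prop:injective}
The natural homomorphism $A*_BJ\to G_1(k)$ is injective.
\end{proposition}

\begin{proof}
An element of the amalgam outside $J$ can be written as
$j_rwj_{r-1}\cdots wj_0$, with $r\geq1$, $j_i\in J$, and $j_i\notin B$ for
$0<i<r$. We show that its image is not in $J$. Put
\[
(x_0,p_0)=j_0(x,p),\qquad (x_i,p_i)=j_i(p_{i-1},-x_{i-1}).
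\]
Regard the elements of $L$ as rational functions of $p_0$ over an algebraic
closure of $k(x_0)$, and let $\deg$ be their degree. Put $d_i=\deg x_i$, so
that $d_0=0$, $d_1=1$ and $d_{i+1}=\deg p_i$. It suffices to prove
\begin{equation}\label{eqn:convex}
d_{i+1}+d_{i-1}\geq2d_i,\qquad 0<i<r,
\end{equation}
since this gives $d_r\geq r$ and hence $x_r\notin k(x_0)=k(x)$.

Write $j_i=P_\varphi T_f$, $y=p_{i-1}$ and $X=x_{i-1}$. Then
$f'(y)=X+\varphi'(y)p_i$ and $\deg y=d_i$. If $\varphi$ is affine, then $f'$
is not a polynomial of degree at most one. It has no simple poles, so its
degree is at least two. This proves \eqref{eqn:convex} in the affine case.

Otherwise $\varphi'(y)=\beta(y-c)^{-2}$. With $Y=y-c$, $P=\beta p_i$ and
$h(Y)=f'(y)$ we have
\[
h(Y)=X+P/Y^2.
\]
Note that $X,P\notin k$. We distinguish three cases.

Suppose that $h$ is bounded at $\infty$. As it has no residue there,
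$h=h_\infty+O(Y^{-2})$. At a pole of $Y$ of order $m$, the order of the zero
of $X-h_\infty$ and the order of the pole of $P$ therefore add up to at
least $2m$. Summing over the poles of $Y$ gives \eqref{eqn:convex}.

Suppose that $Y^2h$ is bounded at $0$. As $h$ has no residue there,
$Y^2h=h_0+O(Y^2)$. At a zero of $Y$ of order $m$, the order of the zero of
$P-h_0$ and the order of the pole of $X$ add up to at least $2m$. Summing
over the zeros of $Y$ gives \eqref{eqn:convex}.

In the remaining case $h$ has a pole at $\infty$ and $Y^2h$ has a pole at
$0$. At every zero or pole of $Y$ of order $m$, one of $X$ and $P$ then has
a pole of order at least $m$. Summing over both kinds of points gives
\eqref{eqn:convex}.
\end{proof}

\section{Reduction of exact pairs}\label{sec:reduction}

We now prove that $A$ and $J$ generate $G_1(k)$. Until
Theorem~\ref{thm:amalgam} we assume that $k$ is algebraically closed.

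Fix two exact pairs $(x,p)$ and $(u,v)$, so that
\begin{equation}\label{eqn:generating}
p\,\dd x-v\,\dd u=\dd S,\qquad S\in L.
\end{equation}
Let $\Lambda$ be an algebraic closure of $k(u)$, and let $C$ be the
projective line over $\Lambda$ with coordinate $v$. In this section $\deg$
is the degree of a function on $C$. We assume that $d=\deg x$ is positive.
The aim is to find $j\in J$ such that the second entry of $j(x,p)$ has
degree less than $d$.

\subsection{Branches}
For $a\in\PP^1(k)$ put $z=x-a$, or $z=1/x$ if $a=\infty$. Expanding
$p\,\dd x/\dd z$ at the points of $C$ above $a$ gives $d$ Puiseux series
$\pi_1,\ldots,\pi_d$ in $z$ with coefficients in $\Lambda$. We call them the
\emph{branches} at $a$. A point with ramification index $e$ has $e$
branches, and these are permuted by $z^{1/e}\mapsto\zeta z^{1/e}$,
$\zeta^e=1$.

\begin{lemma}\label{lem:branches}
Let $\pi$ be a branch at a point of $C$ with ramification index $e$. Put
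$r=1+1/e$ if this point is $v=\infty$, and $r=1-1/e$ otherwise. Then the
coefficient of $z^{-r}$ in $\pi$ is not in $k$. Every nonzero term of lower
exponent has its coefficient in $k$ and its exponent below $-1$.
\end{lemma}

\begin{proof}
The field $L$ is finite over $k(u,z)$, so expansion commutes with
$\partial_u$ and $\partial_z$. By \eqref{eqn:generating},
$\pi=\partial_zS$ and $v=-\partial_uS$. Write $S=\sum S_mz^{m/e}$. At a point
other than $v=\infty$, the function $v$ minus its value is a local
parameter. Hence $\partial_uS_m=0$ for $m<0$ and $\partial_uS_1\neq0$. At
$v=\infty$ we get $\partial_uS_m=0$ for $m<-1$ and
$\partial_uS_{-1}\neq0$. The kernel of $\partial_u$ on $\Lambda$ is $k$, and
$\pi=\sum(m/e)S_mz^{m/e-1}$.
\end{proof}

Put $\epsilon=0$ if the value of $x$ at $v=\infty$ lies in $\PP^1(k)$, and
$\epsilon=1$ otherwise.

\begin{lemma}\label{lem:moving}
The total order of the poles of $p$ at the points of $C$ where
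$x\notin\PP^1(k)$ is $\epsilon$.
\end{lemma}

\begin{proof}
Such a point defines a discrete valuation of $L$ that is trivial on both
$k(u)$ and $k(x)$. Among the valuations trivial on $k(x)$, the form
$\dd p\wedge\dd x$ has a pole only at $p=\infty$. Among those trivial on
$k(u)$, the equal form $\dd v\wedge\dd u$ has a pole only at $v=\infty$. So
$p$ has a pole at our point if and only if the point is $v=\infty$. In that
case the two valuations coincide and the pole is simple.
\end{proof}

\subsection{Two global counts}
Let $u'$ be transcendental over $\Lambda$, let $\Omega$ be an algebraic
closure of $\Lambda(u')$, and let $\Lambda'$ be the algebraic closure of
$k(u')$ in $\Omega$. Then $\Lambda\cap\Lambda'=k$. Fix a $k$-isomorphism
$\Lambda\to\Lambda'$ that sends $u$ to $u'$, and denote its effect by a
prime. For Puiseux series over $\Omega$ we define
\[
s(\xi,\eta)=\max\{0,-\ord_z(\xi-\eta)\},\qquad
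\delta_a(\eta)=\sum_{i=1}^ds(\pi_i,\eta).
\]
If $r_j$ is the number attached to $\pi_j$ in Lemma~\ref{lem:branches}, then
the coefficient of $z^{-r_j}$ in $\pi_j'$ is not in $\Lambda$. Therefore
\begin{equation}\label{eqn:contact}
-\ord_z(\pi_i-\pi_j')\geq r_j\geq0\qquad\text{for all }i,j.
\end{equation}

\begin{lemma}\label{lem:counts}
We have
\begin{equation}\label{eqn:quadratic}
\sum_{a\in\PP^1(k)}\sum_{j=1}^d\delta_a(\pi_j')=2d^2-2\epsilon d,
\end{equation}
and for every $f\in k(x)$,
\begin{equation}\label{eqn:linear}
\sum_{a\in\PP^1(k)}\delta_a(\dd f/\dd z)+\epsilon\geq2d.
\end{equation}
\end{lemma}

\begin{proof}
Let $p_1,\ldots,p_d$ be the conjugates of $p$ over $\Lambda(x)$, and put
$R=\prod_{i,j}(p_i-p_j')\in\Omega(x)$. Write $u=N(x,p)/D(x,p)$ with coprime
polynomials $N,D$ over $k$. The function $N/D$ takes the value $u$ at
$(x,p_i)$ and the value $u'$ at $(x,p_j')$, so $R\neq0$. The divisor of
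$R\,(\dd x)^{d^2}$ on $\PP^1$ has degree $-2d^2$. By \eqref{eqn:contact}, its
order at $a\in\PP^1(k)$ is $-\sum_j\delta_a(\pi_j')$.

Now let $a\in\Omega\setminus k$. If $p_i$ and $p_j'$ had the same finite
value $b$ at $a$, then $(a,b)$ would be a zero of both $N-uD$ and $N-u'D$.
It would be a common zero of $N$ and $D$, which forces $a\in k$. So only
poles contribute to the order at $a$. By Lemma~\ref{lem:moving}, there are
none if $\epsilon=0$. If $\epsilon=1$, the $p_i$ have poles of total order
one over a single point of $\Lambda\setminus k$, where all $p_j'$ are finite.
This point contributes $-d$, and so does its image in
$\Lambda'\setminus k$. This proves \eqref{eqn:quadratic}.

For \eqref{eqn:linear}, regard $(p-f'(x))\,\dd x$ as a rational section of
the pullback to $C$ of the cotangent bundle of $\PP^1$. It is nonzero, and
the bundle has degree $-2d$. Hence it has at least $2d$ poles. Their number
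is the left-hand side of \eqref{eqn:linear}.
\end{proof}

\subsection{A local estimate}
Fix $a\in\PP^1(k)$ and one of the series $\pi'=\pi_j'$, and put $r=r_j$. Let
$cz^{-\lambda}$ be the first nonzero term of $\pi'$ for which $c\notin k$ or
$\lambda$ is not an integer. Let $g$ be the sum of the preceding terms. By
Lemma~\ref{lem:branches} we have $g\in z^{-2}k[z^{-1}]$, and one of the
following holds:
\begin{enumerate}
\item[(a)] $c\notin k$ and $\lambda=r$;
\item[(b)] $c\in k$, $\lambda>\max\{1,r\}$, and $\lambda$ is not an integer.
\end{enumerate}
In particular $\lambda\neq1$, and $\lambda>1$ if $\pi'$ comes from the point
$v=\infty$. Put
\[
s_i=s(\pi_i,g),\qquad E=\sum_{i=1}^d\max\{0,s_i-2\}.
\]

\begin{lemma}\label{lem:local}
If $\lambda<1$, then $\delta_a(g)\leq\delta_a(\pi')$. If $\lambda>1$, then
\begin{equation}\label{eqn:local}
\delta_a(\pi')\geq\min\{2d,\,d+E\},
\end{equation}
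and this inequality is strict when $\pi'$ comes from $v=\infty$.
\end{lemma}

\begin{proof}
Put $t_i=s(\pi_i,\pi')$. We have $t_i=\max\{s_i,\lambda\}$ for all $i$ in
case (a), and for all $i$ with $s_i\neq\lambda$ in case (b). If $\lambda<1$
we are in case (a), and the first assertion follows.

Let $\lambda>1$. Whenever $t_i=\max\{s_i,\lambda\}$ we have
\begin{equation}\label{eqn:easy}
t_i>1+\max\{0,s_i-2\}.
\end{equation}
This settles case (a). In case (b) it remains to consider the set $I$ of
indices with $s_i=\lambda$. Let $b\geq2$ be the denominator of $\lambda$. It
divides the ramification index of $\pi'$, so $r\geq1-1/b$. The inequality is
strict if $\pi'$ comes from $v=\infty$.

Monodromy around $z=0$ permutes the series $\pi_i-g$ with $i\in I$, and
multiplies their leading coefficients by a primitive $b$th root of unity.
Thus at most $|I|/b$ of them have leading coefficient $c$. For these we use
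$t_i\geq r$, which is \eqref{eqn:contact}, and for the others $t_i=\lambda$.
Since $\lambda>r$,
\[
\sum_{i\in I}t_i\geq|I|\,\mu,\qquad
\mu=\Bigl(1-\frac1b\Bigr)\Bigl(\lambda+\frac1b\Bigr).
\]
This is strict if $I$ is nonempty and $\pi'$ comes from $v=\infty$.

Suppose $\lambda<b+1$, so that $1+1/b\leq\lambda\leq b+1-1/b$. The lower
bound on $\lambda$ gives $\mu\geq1+(b-2)/b^2\geq1$. The upper bound is
equivalent to $\mu\geq\lambda-1$. Together with \eqref{eqn:easy} this gives
$\delta_a(\pi')\geq d+E$.

Suppose $\lambda>b+1$, so that $\lambda\geq b+1+1/b$. Then
$\mu\geq b+(b-2)/b^2\geq2$, while $t_i\geq\lambda>2$ for $i\notin I$. This
gives $\delta_a(\pi')\geq2d$. In both cases the final inequality is strict
if $\pi'$ comes from $v=\infty$.
\end{proof}

\subsection{The amalgam}
We combine the local estimate with the two counts.

\begin{proposition}\label{prop:reduction}
There is $j\in J$ such that the second entry of $j(x,p)$ has degree less
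than $d$.
\end{proposition}

\begin{proof}
At each $a\in\PP^1(k)$ choose a series $\pi_j'$ that minimizes
$\delta_a(\pi_j')$, taking one that comes from $v=\infty$ if possible. Let
$D_a$ be the minimum, and let $\lambda_a,g_a,E_a$ be the data attached to the
chosen series. Call $a$ \emph{special} if $\lambda_a>1$. For all but finitely
many $a$ the branches are unramified and have no pole, and then $D_a=0$ and
$g_a=0$. Since no $g_a$ has a residue, there is $f\in k(x)$ such that
$\dd f/\dd z-g_a$ is regular at $a$ for every $a$.

By \eqref{eqn:quadratic}, $\sum_aD_a\leq2d-2\epsilon$. Hence there are two
possibilities:
\begin{enumerate}
\item[(i)] $\sum_aD_a+\epsilon<2d$;
\item[(ii)] $\epsilon=0$ and $\sum_aD_a=2d$.
\end{enumerate}
In case (i) there is a special point $a^*$. Otherwise
Lemma~\ref{lem:local} would give
$\sum_a\delta_a(\dd f/\dd z)+\epsilon<2d$, contrary to \eqref{eqn:linear}. In
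case (ii) every $\pi_j'$ is a minimizer at every point. We then let $a^*$ be
the value of $x$ at $v=\infty$. The series chosen at $a^*$ comes from
$v=\infty$, so $a^*$ is special and \eqref{eqn:local} is strict there.

In both cases we obtain
\[
\min\{2d,\,d+E_{a^*}\}+\sum_{a\neq a^*}D_a+\epsilon<2d,
\]
and consequently
\begin{equation}\label{eqn:drop}
E_{a^*}+\sum_{a\neq a^*}D_a+\epsilon<d.
\end{equation}
A special point has $D_a\geq d$ by \eqref{eqn:local}, so $a^*$ is the only
one.

Let $\varphi=1/z$, where $z$ is the local coordinate at $a^*$, and take
$j=P_\varphi T_{-f}$. The second entry of $j(x,p)$ is
$(p-f'(x))/\varphi'(x)$, and we count its poles on $C$. Above
$a\in\PP^1(k)\setminus\{a^*\}$ there are $\delta_a(g_a)\leq D_a$ of them.
Above $a^*$ there are $E_{a^*}$, because $\dd z/\dd\varphi=-z^2$. Elsewhere
there are $\epsilon$, by Lemma~\ref{lem:moving}. The total is less than $d$
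by \eqref{eqn:drop}.
\end{proof}

\begin{theorem}\label{thm:amalgam}
For every field $k$ of characteristic zero, $G_1(k)=A*_BJ$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:injective} we only need to show that $A$ and $J$
generate. First let $k$ be algebraically closed, and let $(u,v)$ be an exact
pair. If $\deg x>0$, take $j$ from Proposition~\ref{prop:reduction}. The
first entry of the exact pair $wj(x,p)$ then has smaller degree than $x$.
After finitely many steps we reach an exact pair whose first entry lies in
$k(u)$. By Lemma~\ref{lem:J} it differs from $(u,v)$ by an element of $J$.

Now let $k$ be arbitrary and $g\in G_1(k)$. If $g\in B(\bar k)$, then
$g\in B(k)$. Otherwise write $g=g_1\cdots g_r$ over $\bar k$, with factors
lying alternately in $A\setminus B$ and $J\setminus B$. A Galois automorphism
$\tau$ carries this to another such expression for $g$. By the normal form
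theorem for amalgams \cite[\S I.1.2]{S1}, $g_1^{-1}\tau(g_1)\in B(\bar k)$.
This is a continuous Galois cocycle. The algebraic group $B$ is an iterated
extension of one multiplicative group and three additive groups, so the
cocycle is a coboundary \cite[Ch.~X, \S1]{S2}.

After multiplying $g_1$ on the right by an element of $B(\bar k)$, we may
therefore assume that it is defined over $k$. It then lies in $A(k)$ or
$J(k)$. For $J$ we use here that a function in $k(x)$ with a primitive in
$\bar k(x)$ has one in $k(x)$, by averaging. Induction on $r$, applied to
$g_1^{-1}g$, completes the proof.
\end{proof}

\section{Unitary operators}\label{sec:operators}

We now pass to a local field $F$. The construction works in one variable,
with the remaining position coordinates as parameters. Let $n\geq1$ and
write
\[
s=(x_1,\ldots,x_{n-1}),\qquad \sigma=(p_1,\ldots,p_{n-1}),\qquad
(x,p)=(x_n,p_n),\qquad K=F(s).
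\]
For $n=1$ we have $K=F$.

\subsection{Transformations that fix the parameters}
Let $\Gamma_n$ be the group of all $g\in G_n(F)$ with $g^*s=s$.

\begin{lemma}\label{lem:extension}
The action on $(x,p)$ defines a surjective homomorphism
$\Gamma_n\to G_1(K)$. Its kernel is central and consists of the maps $T_f$
with $f\in K$.
\end{lemma}

\begin{proof}
Let $g\in\Gamma_n$. The functions $X=g^*x$, $P=g^*p$ and
$g^*\sigma_i-\sigma_i$ Poisson commute with all $s_l$, so they lie in
$K(x,p)$. The same holds for $g^{-1}$, so $K(X,P)=K(x,p)$. In the identity
$g^*\theta-\theta=\dd S$ no $\dd\sigma_i$ occurs, so $S\in K(x,p)$. The
identity then says that $(X,P)$ is an exact pair over $K$ with primitive $S$,
and that
\[
g^*\sigma_i=\sigma_i+\partial_{s_i}S-P\,\partial_{s_i}X.
\]
Conversely, this formula lifts any exact pair over $K$. The primitive $S$ is
unique up to an element of $K$, which gives the description of the kernel.
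The formula also shows that the kernel is central.
\end{proof}

Let $\widetilde A,\widetilde J,\widetilde B$ be the preimages in $\Gamma_n$ of
$A(K),J(K),B(K)$. By Theorem~\ref{thm:amalgam} and
Lemma~\ref{lem:extension},
\begin{equation}\label{eqn:fibred-amalgam}
\Gamma_n=\widetilde A*_{\widetilde B}\widetilde J.
\end{equation}
The group $\widetilde J$ consists of the maps $P_\varphi T_f$ with
$\varphi\in\PGL_2(K)$ and $f\in K(x)$.

For $a\in K$ put $t(a)=T_{ax^2/2}$ and $\bar t(a)=w^{-1}t(a)w$. For $a\neq0$
let $h(a)$ be the cotangent lift of $(s,x)\mapsto(s,x/a)$. These maps and $w$
commute with the scalings $(s,\sigma,x,p)\mapsto(s,c^2\sigma,cx,cp)$. No
nontrivial element of the kernel in Lemma~\ref{lem:extension} does so. Hence
they generate a subgroup of $\widetilde A$ that maps isomorphically onto
$\SL_2(K)$, and we identify the two. Thus
\[
\widetilde A=H\rtimes\SL_2(K),
\]
where $H\subset\widetilde B$ is the preimage of the translation group $K^2$.
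In $\SL_2(K)$ we have
\begin{equation}\label{eqn:relations}
wh(a)w^{-1}=h(1/a),\qquad w^2=h(-1),\qquad
t(a)\,\bar t(1/a)\,t(a)=h(a)w^{-1}.
\end{equation}
Together with the multiplication in the triangular group generated by the
$t(a)$ and $h(a)$, these are defining relations. Indeed, they suffice to
bring every word into Bruhat normal form.

\subsection{The representation}
Let $\mathcal D$ be the group of unitary operators on $L^2(F^n)$ that commute
with all multiplications by bounded functions of $s$. Its elements are the
measurable families, indexed by $s$, of unitary operators on $L^2(F)$. Let
$\mathcal W$ be the central subgroup of $\mathcal D$ generated by the scalars
and by the functions $s\mapsto\gamma(a(s))$ with $a\in K^\times$. Here
$\gamma$ is the Weil index of Appendix~\ref{app:weil}.

\begin{theorem}\label{thm:fibred}
There is a unique homomorphism $\Gamma_n\to\mathcal D/\mathcal W$ that is
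given by \eqref{eqn:operators} on $\widetilde J$ and on $w$.
\end{theorem}

\begin{proof}
Uniqueness follows from \eqref{eqn:fibred-amalgam}. The operators
\eqref{eqn:operators} define a projective representation of $\widetilde J$,
since $T_fP_\varphi=P_\varphi T_{f\circ\varphi}$ and the operators satisfy the
same rule. In the notation of the appendix, $t(a)$ and $h(a)$ act for almost
every $s$ by $M(a(s))$ and $D(a(s))$.

The first two relations in \eqref{eqn:relations} hold for the operators. By
Lemma~\ref{lem:gauss}, the third holds up to the factor $\gamma(a(s))$. So we
obtain a homomorphism $\SL_2(K)\to\mathcal D/\mathcal W$.

We check that it is compatible with the action on $H$. For $t(a)$ and $h(a)$
this is part of the representation of $\widetilde J$. The group $H$ is
generated by the maps $T_r$, $T_{rx}$ and $P_{x\mapsto x+r}$ with $r\in K$.
Conjugation by $w$ sends them to $T_r$, $P_{x\mapsto x+r}$ and $T_{-rx}$, and
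conjugation by $\cF$ has the same effect on their operators. We therefore
have a homomorphism on $\widetilde A$ that agrees on $\widetilde B$ with the
one on $\widetilde J$. Now apply \eqref{eqn:fibred-amalgam}.
\end{proof}

If $n=1$ or $F=\C$, the group $\mathcal W$ consists of scalars. Since
$\Gamma_1=G_1(F)$, we obtain the positive answer in one degree of freedom.

\begin{corollary}\label{cor:rank-one}
For every local field $F$ of characteristic zero, the formulas
\eqref{eqn:operators} extend uniquely to a projective unitary representation
of $G_1(F)$ on $L^2(F)$. Its restriction to $A(F)$ is Weil's representation.
For $F=\C$ and any $n$, they extend uniquely to a projective unitary
representation of $\Gamma_n$.
\end{corollary}

\section{The obstruction in several variables}\label{sec:obstruction}

For $n\geq2$ the factor $\gamma(a(s))$ in the proof of
Theorem~\ref{thm:fibred} need not be constant. We show that it cannot be
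removed by any other choice of operators. We keep the notation of
Section~\ref{sec:operators}.

\subsection{Weyl operators with parameters}
Let $\mathcal M$ be the ring of measurable functions $F^{n-1}\to F$ modulo
equality almost everywhere. For $z=(a,b)\in F^2$ put
\[
W(z)\xi(x)=\psi(bx-ab/2)\,\xi(x-a).
\]
These operators act irreducibly on $L^2(F)$. For $v\in\mathcal M^2$, the family
$W(v(s))$ defines an element $W(v)$ of $\mathcal D$. We write $R\sim R'$ if
$R,R'\in\mathcal D$ differ by a function of $s$. Note that $W(v)\sim W(v')$
only if $v=v'$.

\begin{lemma}\label{lem:weyl}
Let $R\in\mathcal D$, and let $m$ be a $2\times2$ matrix over $\mathcal M$.
Suppose that $RW(z)R^{-1}\sim W(mz)$ for all $z\in F^2$. Then
$RW(v)R^{-1}\sim W(mv)$ for all $v\in\mathcal M^2$. If $m$ is the identity,
then $R\sim W(v)$ for some $v\in\mathcal M^2$.
\end{lemma}

\begin{proof}
For almost every $s$, the operator $R(s)W(z)R(s)^{-1}$ is a scalar multiple
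of $W(m(s)z)$ for all $z$ in a countable dense subset of $F^2$. By strong
continuity this then holds for all $z$, which proves the first assertion.

If $m$ is the identity, the functions $RW(z)R^{-1}W(z)^{-1}$ form a strongly
continuous unitary representation of $F^2$ by functions of $s$. By the
spectral theorem they are equal to $W(v)W(z)W(v)^{-1}W(z)^{-1}$ for some
$v\in\mathcal M^2$. Then $W(v)^{-1}R$ commutes with every $W(z)$, so it is a
function of $s$.
\end{proof}

\subsection{Nonexistence of an extension}

\begin{theorem}\label{thm:no-extension}
Let $n\geq2$ and $F\neq\C$. There is no projective unitary representation of
$G_n(F)$ on $L^2(F^n)$ whose restriction to the translations is the
Schr\"odinger representation.
\end{theorem}

\begin{proof}
Suppose that $\rho$ is such a representation. We use only its restriction to
$\widetilde A$, and we write $\rho(g)$ for any unitary representative.

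\emph{Step 1: the operators lie in $\mathcal D$.}
The group $\widetilde A$ is perfect. Indeed, $\SL_2(K)\ltimes K^2$ is perfect,
and each $T_r$ with $r\in K$ is a commutator of $T_{\pm rx}$ and
$P_{x\mapsto x+1}$. For such an $r$, the commutator of $\rho(T_r)$ and
$\rho(g)$ is a scalar, and it is a character of $g\in\widetilde A$. It is
therefore equal to one.

For linear $r$, the map $T_r$ is a translation and acts by $\psi(r(s))$. Hence
$\rho(\widetilde A)\subset\mathcal D$. For general $r\in K$, the operator
$\rho(T_r)$ commutes with all $W(z)$, so it is a function of $s$.

\emph{Step 2: a ring homomorphism $K\to\mathcal M$.}
Let $e\in H$ have image $v\in K^2$. Its commutator with a translation in
$(x,p)$ is some $T_r$ with $r\in K$. By Step~1 and Lemma~\ref{lem:weyl},
$\rho(e)\sim W(\Phi(v))$. The map $\Phi:K^2\to\mathcal M^2$ defined in this way
is additive, and it is the identity on $F^2$.

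For $g\in\SL_2(K)$ and $v\in K^2$ we have
\begin{equation}\label{eqn:covariance}
\rho(g)\,W(\Phi(v))\,\rho(g)^{-1}\sim W(\Phi(gv)).
\end{equation}
If $g\in\SL_2(F)$, then \eqref{eqn:covariance} for $v\in F^2$ and
Lemma~\ref{lem:weyl} give $\Phi(gv)=g\Phi(v)$ for all $v\in K^2$. Taking
$g=t(1)$ shows that $\Phi(0,r)=(0,\phi(r))$ for some additive map
$\phi:K\to\mathcal M$. Taking $g=w$ shows that $\Phi(r,0)=(\phi(r),0)$. Taking
$g=t(b)$ with $b\in F$ shows that $\phi$ is $F$-linear.

For arbitrary $g\in\SL_2(K)$ and $z\in F^2$ it follows that
$\Phi(gz)=\phi(g)z$, where $\phi$ is applied to the entries of $g$. A second
use of Lemma~\ref{lem:weyl} gives $\Phi(gv)=\phi(g)\Phi(v)$ for all
$v\in K^2$. With $g=t(a)$ and $v=(r,0)$ this reads
$\phi(ar)=\phi(a)\phi(r)$. Thus $\phi$ is a homomorphism of $F$-algebras. In
particular $\phi(a)$ is nonzero almost everywhere when $a\neq0$.

\emph{Step 3: the unipotent elements.}
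Let $g$ be one of $t(a)$, $h(a)$, $w$, and let $U_g$ be the corresponding
operator $M(\phi(a))$, $D(\phi(a))$, $\cF$. By Step~2, conjugation by
$\rho(g)$ and by $U_g$ act in the same way on the $W(z)$, up to functions of
$s$. So $\rho(g)\sim W(v_g)U_g$ for some $v_g\in\mathcal M^2$, by
Lemma~\ref{lem:weyl}.

From now on we consider $\rho$ on $\SL_2(K)$ only. After conjugating it by
$W(-v_{h(-1)}/2)$, we may assume that $\rho(h(-1))\sim D(-1)$. The element
$h(-1)$ is central, and $D(-1)$ commutes with each $U_g$ and conjugates $W(v)$
to $W(-v)$. Hence $v_g=0$ for all these $g$.

Write $\rho(t(a))=\vartheta_aM(\phi(a))$, where $\vartheta_a$ is a function of
$s$, defined up to a constant factor. Modulo constants we have
$\vartheta_{a+b}=\vartheta_a\vartheta_b$. The relation
$h(2)t(a)h(2)^{-1}=t(4a)$ gives $\vartheta_{4a}=\vartheta_a$, so that
$\vartheta_{3a}$ is constant for every $a\in K$. Hence every $\vartheta_a$ is
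constant. Up to scalars, therefore,
\[
\rho(t(a))=M(\phi(a)),\qquad \rho(\bar t(a))=\cF^{-1}M(\phi(a))\cF.
\]

\emph{Step 4: the Hilbert symbol.}
By \eqref{eqn:relations},
\[
h(a)=t(a)\bar t(1/a)t(a)\,\bigl(t(1)\bar t(1)t(1)\bigr)^{-1}.
\]
Step~3 and Lemma~\ref{lem:gauss} now give
$\rho(h(a))=\gamma(\phi(a))D(\phi(a))$ up to a scalar. Since
$h(a)h(b)=h(ab)$, it follows from \eqref{eqn:hilbert} that the Hilbert symbol
$(\phi(a),\phi(b))$ is almost everywhere constant, for all $a,b\in K^\times$.

Choose a nonsquare $b\in F^\times$, and let $\chi=(\,\cdot\,,b)$. This is a
nontrivial locally constant character of $F^\times$. Put $\eta=\phi(s_1)$. For
every $c\in F$ the function $\eta-c=\phi(s_1-c)$ is nonzero almost everywhere,
so the essential range of $\eta$ contains two different points $y_1,y_2$.
Choose $c\in F\setminus\{y_1,y_2\}$ such that
$\chi\bigl((y_1-c)/(y_2-c)\bigr)=-1$. This is possible because the quotient
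takes every value other than $0$ and $1$. Then $\chi(\eta-c)$ takes both
values $\pm1$ on sets of positive measure. This contradicts the previous
paragraph, with $a=s_1-c$.
\end{proof}

\begin{remark}
The proof applies to every group of birational symplectomorphisms that
contains $\widetilde A$ and the translations, and so also to the group of all
of them. For the operators \eqref{eqn:operators} the failure is explicit.
Express $h(s_1)h(-1)h(-s_1)^{-1}=1$ in terms of $t$ and $\bar t$ as in Step~4.
For $F=\R$, the corresponding product of operators is multiplication by the
sign of $s_1$.
\end{remark}

\appendix
\section{The Weil index}\label{app:weil}

We use the following results of Weil \cite{W}. For $a\in F^\times$ there is a
number $\gamma(a)$ of absolute value one such that, as tempered distributions,
\begin{equation}\label{eqn:fresnel}
\int_F\psi\Bigl(\frac{ay^2}{2}+xy\Bigr)\dd y
=\gamma(a)\,|a|^{-1/2}\,\psi\Bigl(-\frac{x^2}{2a}\Bigr).
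\end{equation}
It depends only on the class of $a$ modulo squares. In particular it is
locally constant, and it is constant if $F=\C$. It is related to the quadratic
Hilbert symbol by
\begin{equation}\label{eqn:hilbert}
\gamma(a)\gamma(b)=(a,b)\,\gamma(1)\gamma(ab).
\end{equation}
If $F\neq\C$, then $F^\times$ contains a nonsquare $b$, and $(\,\cdot\,,b)$ is
a nontrivial character for every such $b$; see \cite[Ch.~XIV]{S2} for the
nonarchimedean case.

Define unitary operators on $L^2(F)$ by
\[
M(a)\xi(x)=\psi(ax^2/2)\,\xi(x),\qquad D(a)\xi(x)=|a|^{1/2}\xi(ax).
\]

\begin{lemma}\label{lem:gauss}
For $a\in F^\times$,
\[
M(a)\,\cF^{-1}M(1/a)\cF\,M(a)=\gamma(a)\,D(a)\cF^{-1}.
\]
\end{lemma}

\begin{proof}
By \eqref{eqn:fresnel} and $\gamma(1/a)=\gamma(a)$, the operator
$\cF^{-1}M(1/a)\cF$ has the kernel $\gamma(a)|a|^{1/2}\psi(-a(x-x')^2/2)$. The
two outer factors change it to $\gamma(a)|a|^{1/2}\psi(axx')$, which is the
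kernel of the right-hand side.
\end{proof}

\end{document}
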